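# Reversible branching–coalescing systems: complete convergence at every density and the Brownian net limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider finite-range particle systems on $\mathbb Z^d$ that are reversible for a Bernoulli measure, in which particles branch but are never created spontaneously. No monotonicity or duality is assumed. We prove that, in every dimension and at every density, the system converges exponentially fast to equilibrium from every nonempty configuration, on a linearly growing region. This settles the conjectures on convergence to equilibrium for the one-spin facilitated Fredrickson–Andersen model (FA-1f). It also gives a linear mixing time and classifies the stationary measures. In one dimension we prove that, at low density, FA-1f and the biased annihilating branching process rescale to the branching–coalescing point set of the Brownian net.

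## 1. Introduction

Sun and Swart [SS] proved two basic facts about branching–coalescing random walks on $\mathbb Z$. The walks converge to a reversible Bernoulli measure from every nonempty state [SS, Proposition 1.14]. For weak branching, they rescale to the Brownian net. In [SS, §1.11] they raised the question of universality, naming Schlögl models and the biased annihilating branching process (BABP) as candidates.

Their methods rely on monotonicity and duality. Without these tools even the first fact is a well-known open problem, studied mostly for the FA-1f model of glassy dynamics [FA], [HT, Chapter 7]. We prove the first fact for a general class of reversible systems, and the scaling limit for FA-1f and the BABP.

### Models

Let $V$ be $\mathbb Z^d$ or a finite box. Distances are in the sup norm, and $B(x,r)$ is the ball in $V$. A configuration $\eta\in\{0,1\}^V$ is identified with its set of particles. Fix $q\in(0,1)$, put $p=1-q$ and $\lambda=q/p$, and let $\pi$ be the Bernoulli product measure with density $q$.

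Fix an integer $\rho\ge1$. A *move* is a pair $m=(x,S)$ with $\emptyset\ne S\subset B(x,\rho)$, and $x$ is its *centre*. It changes $\eta$ to $\eta^m=\eta\triangle S$ at a rate $k_m(\eta)\in[0,M]$ that depends only on $\eta\cap B(x,\rho)$. We assume:

* **(R) Reversibility.** $\lambda^{|\eta\cap S|}k_m(\eta)$ is invariant under $\eta\mapsto\eta^m$.
* **(V) The vacuum is inactive.** $k_m(\eta)=0$ if $\eta\cap B(x,\rho)=\emptyset$.
* **(B) Branching and coalescence.** $k_{(x,\{x\})}(\eta)\ge\kappa>0$ if a nearest neighbour of $x$ is occupied.

Translation invariance is not required. Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $d,q,\rho,M,\kappa$.

In the main examples, site $x$ is resampled from Bernoulli$(q)$ at rate $c_x(\eta)$. For **FA-1f**, $c_x$ is the indicator that $x$ has an occupied neighbour. (Our particles are the "vacancies" or "infections" of that literature.) For the **BABP** [NS], $c_x$ is the number of occupied neighbours. The class also contains continuous-time nearest-neighbour branching–coalescing walks, and all these models with stirring added.

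### Results

**Theorem 1.** *Let $V=\mathbb Z^d$, $d\ge1$, $q\in(0,1)$, and assume (R), (V), (B). For all $\eta\neq\emptyset$, $x\in\mathbb Z^d$ and $t\ge0$,*
$$\big\|\mathbb P_\eta\big(\eta_t\cap B(x,ct)\in\cdot\,\big)-\pi_{B(x,ct)}\big\|_{\rm TV}\le C\exp\big(C\operatorname{dist}(x,\eta)-ct\big).$$

Integrating over the initial state gives three consequences.

1. From any initial law $\nu$, the law of $\eta_t$ converges to $\nu(\{\emptyset\})\delta_\emptyset+(1-\nu(\{\emptyset\}))\pi$.
2. If $\operatorname{dist}(0,\eta)$ has an exponential tail under $\nu$, expectations of local functions converge exponentially fast.
3. Every stationary law is a mixture of $\delta_\emptyset$ and $\pi$.

For FA-1f on $\mathbb Z$, the first two statements prove Conjectures 1 and 2 of Martinelli, Shapira and Toninelli [MST]. The third is the FA-1f case of their Conjecture 3. The next theorem gives the linear mixing time conjectured in [MST, §1.1].

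**Theorem 2.** *Let $V=\{1,\dots,n\}^d$ with $n\ge C$, and assume (R), (V), (B). The total variation mixing time of the chain on nonempty configurations lies between $cn$ and $Cn$.*

For the scaling limit take $d=1$ and fix $\beta>0$. Let $c_x$ equal $0$, $1$ or $\beta$ when $x$ has zero, one or two occupied neighbours. Thus $\beta=1$ is FA-1f and $\beta=2$ is the BABP.

Let $\mathcal F$ be the compact space of closed subsets of $\mathbb R$ with the Fell topology. For $K\in\mathcal F$, let $\xi^K_t$ be the set of positions at time $t$ of the paths of the standard Brownian net that start in $K\times\{0\}$. This is the *branching–coalescing point set*, a Feller process [SS, Theorem 1.11].

**Theorem 3.** *Let $q\to0$, and take arbitrary initial configurations with $\frac q2\eta_0\to K$ in $\mathcal F$. Then*
$$\big(\tfrac q2\,\eta_{4t/q^3}\big)_{t\ge0}\ \Longrightarrow\ (\xi^K_t)_{t\ge0}\qquad\text{in }D([0,\infty),\mathcal F).$$

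Theorem 3 concerns the process of particle configurations. We do not claim convergence of collections of genealogical paths.

### Previous results

For FA-1f, Blondel, Cancrini, Martinelli, Roberto and Toninelli [BCMRT] proved convergence for $q>1/2$, assuming uniformly bounded exponential moments for the initial distance to the nearest particle. Their rate is exponential for $d=1$ and stretched exponential for $d\ge2$. Exponential convergence and linear mixing in general dimension were known for $q$ close to $1$ [MV, HTo]. In $d=1$, front motion and cutoff are known above a threshold in $q$ [BDT, E]. Stationary laws were classified for $d=1$, and under translation invariance for $d\ge2$ [MST]. Convergence for all $q$ is listed as open, even on $\mathbb Z$, in the recent paper [GM].

The BABP has duality relations that FA-1f lacks. They give convergence for all $q$ from translation-invariant laws [Su], at an exponential rate from product laws [MST].

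Convergence to the Brownian net has been proved for several systems built from branching–coalescing paths [SS, EFS, SSY, RS]. These systems are monotone, whereas those of Theorem 3 are not.

### Idea of the proof

We measure free energy relative to the vacuum, localized at a scale $R$. Suppose a hole of radius $R$ persists with $N$ particles around it. By isoperimetry, its boundary dissipates free energy at rate about $N/R$ or more. By reversibility, free energy flows in at rate at most about $N/R^2$. The local free energy therefore becomes negative and then diverges exponentially, which is impossible. We apply this argument to the process *conditioned* to keep the hole, and obtain a bound on the probability that the hole persists.

Bounding entropy flux by entropy production goes back to Holley and Stroock [HS], and spatially weighted entropies to Fritz [Fr]. The use of log-Sobolev inequalities on nonempty blocks comes from [BCMRT]. Section 6 develops an approximate form of the empty-interval method [BBD].

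## 2. Preliminaries

The *restriction* of the system to a box $U\subset V$ keeps the moves with $\{x\}\cup S\subset U$ and evaluates their rates with vacuum outside $U$. It again satisfies (R), (V), (B).

**(P1) Finite speed of propagation.** The process started from $\eta$, and its restriction to $U=B(x,2r)$ started from $\eta\cap U$, can be coupled to agree on $B(x,r)$ throughout $[0,c_0r]$, except with probability $Ce^{-cr}$. This is the standard path-counting bound in the graphical construction.

**(P2) Tagged particles.** If $k_m(\eta)>0$, then $k_m(\eta^m)>0$ by (R). So by (V), a particle is present within distance $\rho$ of the centre after every move. Tag a particle and, whenever it is removed, pass the tag to such a particle. The tag makes jumps of size at most $2\rho$, and its jump times are dominated by a Poisson process of rate $C$.

**(P3) Block inequalities.** For finite connected $Q$, let $\pi_Q^+$ be $\pi_Q$ conditioned on being nonempty. Put
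$$\mathcal E(Q;g)=\sum_{x\in Q}\pi\Big(\mathbf 1\{x\text{ has a neighbour in }\eta\cap Q\}\,\big(g(\eta\triangle\{x\})-g(\eta)\big)^2\Big).$$
For all functions $g$ on $\{0,1\}^Q$,
$$\operatorname{Var}_{\pi_Q^+}(g)\le C\,\mathcal E(Q;g),\qquad \operatorname{Ent}_{\pi_Q^+}(g^2)\le C|Q|\,\mathcal E(Q;g).$$
The first inequality is the uniform spectral gap of FA-1f, valid for every $q$ [CMRT, Theorem 6.4]. The second follows from it by the standard bound in [DS]. Both are stated in this form in [BCMRT, §3].

## 3. A local entropy inequality

Fix $o\in V$ and a large integer $R$. Put
$$\ell=\lceil\log^2R\rceil,\qquad B_j=B(o,j\rho),\qquad \langle X\rangle=\frac1R\sum_{j\ge3R}e^{-j/R}X_j .$$
For nonnegative sequences of polynomial growth, shifting the index gives
$$\langle X_{\cdot+i}\rangle\le e^{i/R}\langle X\rangle\quad(i\ge0),\qquad \langle X-X_{\cdot-2}\rangle\le\frac2R\langle X\rangle. \tag{1}$$

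Let $\mu=\mu_t$ be probability measures with strictly positive finite-dimensional marginals, evolving with *tilted* rates $k_mu_m$:
$$\frac d{dt}\mu_t(\varphi)=\sum_m\mu_t\big(k_mu_m\,(\varphi(\eta^m)-\varphi(\eta))\big)\quad\text{for local }\varphi.$$
Here $u_m=u_m(t,\eta)\ge0$ is continuous in $t$, and $u_m\equiv1$ if $V$ is infinite. The cost of the tilt is
$$I=\sum_mI_m,\qquad I_m=\mu(k_m\Phi(u_m)),\qquad \Phi(u)=u\log u-u+1 .$$

Let $f_j=g_j^2$ be the density with respect to $\pi$ of the marginal of $\mu$ on $B_j$. For $\zeta\subset B_j$ write $\zeta^m=\zeta\triangle(S\cap B_j)$, and set
$$w_m^j(\zeta)=\mu\big(k_m\mathbf 1\{\eta\cap B_j=\zeta\}\big),\qquad \Delta_m^j=\frac12\sum_\zeta\Big(\sqrt{w_m^j(\zeta)}-\sqrt{w_m^j(\zeta^m)}\Big)^2 .$$
By Cauchy–Schwarz, $\Delta_m^j$ is nondecreasing in $j$. Define the entropy, particle number, dissipation and activity by
$$H_j=\pi(f_j\log f_j),\quad N_j=\mu(|\eta\cap B_j|),\quad D_j=\sum_m\Delta_m^j,\quad A_j=\sum_m\mu(k_m),$$
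where both sums run over moves centred in $B_{j+1}$.

**Lemma 4.** *Assume (R). For $R$ larger than an absolute constant, and with $C=C(d,\rho,M)$,*
$$\frac d{dt}\langle H\rangle\le3I-\langle D\rangle+\frac{50\ell^2}{R^2}\langle A\rangle+C(pq)^{-C}R^de^{-\ell/2}. \tag{2}$$
*For infinite $V$, this is understood in time-integrated form.*

**Proof.** Fix $j$. Only moves centred in $B_{j+1}$ affect $B_j$. Such a move contributes $\mu(k_mu_m\psi)$ to $H_j'$, where $\psi(\zeta)=\log(f_j(\zeta^m)/f_j(\zeta))$. Young's inequality $uy\le\Phi(u)+e^y-1$ gives, for any $s>0$,
$$\mu(k_mu_m\psi)\le sI_m+s\sum_\zeta w_m^j(\zeta)\big(e^{\psi(\zeta)/s}-1\big). \tag{3}$$

*Interior moves* are those centred in $B_{j-1}$. For these, $w_m^j=f_j\pi k_m$, and $\pi k_m$ is invariant under the move by (R). Hence $w_m^j(\zeta)e^{\psi(\zeta)/2}=(w_m^j(\zeta)w_m^j(\zeta^m))^{1/2}$. With $s=2$, the right side of (3) equals $2I_m-2\Delta_m^j$.

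*Boundary moves* are those centred in $B_{j+1}\setminus B_{j-1}$. For these take $s=R/4\ge\ell$. Group the sum in (3) into pairs $\{\zeta,\zeta^m\}$, labelled so that $\psi=\psi(\zeta)>0$; terms with $\psi=0$ vanish. With $w=w_m^j(\zeta)$ and $w'=w_m^j(\zeta^m)$, a pair contributes
$$\begin{aligned}s(1-e^{-\psi/s})(we^{\psi/s}-w')&\le\psi(w-w')_++\psi w(e^{\psi/s}-1)\\&\le s(\sqrt w-\sqrt{w'})^2+\frac2s\,w\psi^2e^{\psi/s}.\end{aligned}$$
We used $(w-w')_+\le2\sqrt w\,|\sqrt w-\sqrt{w'}|$ and $e^y-1\le ye^y$.

Over pairs with $\psi\le\ell$, the last term sums to at most $8e\ell^2R^{-1}\mu(k_m)$. For the other pairs use
$$w\le M\mu(\zeta)\le M(pq)^{-|S|}e^{-\psi}\mu(\zeta^m).$$
Their last terms then sum to at most $C(pq)^{-C}e^{-\ell/2}$. Altogether,
$$H_j'\le2I-2D_j+\sum_{m\text{ boundary}}\Big[\tfrac R4I_m+\big(\tfrac R4+2\big)\Delta_m^j+\tfrac{8e\ell^2}R\mu(k_m)+C(pq)^{-C}e^{-\ell/2}\Big].$$

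The boundary sum of $\mu(k_m)$ equals $A_j-A_{j-2}$. By monotonicity in $j$, the boundary sum of $\Delta_m^j$ is at most $D_j-D_{j-2}$. Each move is a boundary move for at most two values of $j$. Now apply $\langle\cdot\rangle$ and (1), noting that $(R/4+2)(2/R)\le1$ and $16e<50$. ∎

## 4. Holes do not persist

**Proposition 5.** *Let $R\ge C$ and $T=R^{3/2}$. Let $V$ be $\mathbb Z^d$ or a box with all sides at least $\rho R^2$. If $\eta\cap B_{2R}\ne\emptyset$, then*
$$\mathbb P_\eta(\eta_t\cap B_R=\emptyset\text{ for all }t\le T)\le2e^{-\ell}.$$

**Proof.** By (P1), we may replace $V$ by the finite box $B_{R^2}$ and prove the bound $e^{-\ell}$ there. Suppose instead that the probability is $Z>e^{-\ell}$. We write $\epsilon_R$ for error bounds that decay faster than every power of $R$, uniformly in all other choices.

**Step 1: conditioning.** Let $h_t(\zeta)$ be the probability, starting from $\zeta$, that $B_R$ is vacant throughout $[0,T-t]$. The process conditioned on the event in the statement has tilt $\tilde u_m(t,\zeta)=h_t(\zeta^m)/h_t(\zeta)$. Let $\tilde\mu_t$ be its law at time $t$. On the support of $\tilde\mu_t$, the backward equation gives $\partial_t\log h_t=-\sum_mk_m(\tilde u_m-1)$. Therefore
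$$\frac d{dt}\tilde\mu_t(\log h_t)=\sum_m\tilde\mu_t\big(k_m\Phi(\tilde u_m)\big).$$
So the total cost over $[0,T]$ is $\log(1/Z)\le\ell$.

To get positive densities, put $\mu_t=(1-e^{-\ell})\tilde\mu_t+e^{-\ell}\pi$. Since $\pi$ is stationary, $\mu_t$ evolves with the tilt defined by $\mu_tu_m=(1-e^{-\ell})\tilde\mu_t\tilde u_m+e^{-\ell}\pi$. Using convexity of $\Phi$, we obtain
$$\int_0^TI\,dt\le\ell,\qquad \mu_t(\eta\cap B_R\ne\emptyset)\le e^{-\ell}. \tag{4}$$

By (P2), a tag started in $B_{2R}$ leaves $B_{3R}$ by time $\sqrt R$ with unconditioned probability at most $e^{-R}$. Its conditioned probability is at most $e^{\ell-R}$. Hence
$$\mu_t(\eta\cap B_R=\emptyset,\ \eta\cap B_{3R}\neq\emptyset)\ge\tfrac12\qquad(t\le\sqrt R). \tag{5}$$

Define the free energy relative to the vacuum by
$$F_j=H_j-|B_j|\log\frac1p=\sum_{\zeta\subset B_j}\mu(\zeta)\log\frac{\mu(\zeta)}{\lambda^{|\zeta|}}.$$
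Then $|\langle F\rangle|\le CR^d$ and $\langle F\rangle'=\langle H\rangle'$.

**Step 2: positive free energy dissipates quickly.** Put $\mathcal E_j=\mathcal E(B_j;g_j)$. A flip at $x\in B_j$ is an interior move for $B_{j+1}$. Also, $g_j$ is the $L^2(\pi)$ norm of $g_{j+1}$ in the additional variables. So the triangle inequality and (B) give
$$\mathcal E_j\le\mathcal E(B_j;g_{j+1})\le CD_{j+1}.$$
By (1), $\langle\mathcal E\rangle\le C\langle D\rangle$.

For $j\ge3R$, split each side of $B_j$ into intervals with lengths in $[\ell,2\ell]$. This partitions $B_j$ into a grid of blocks. For a block $Q$, let $\nu$ be a law on $\{0,1\}^Q$, let $a=\nu(\eta\ne\emptyset)$, and let $\nu^+$ be $\nu$ conditioned on being nonempty. The chain rule for relative entropy and (P3) give
$$\begin{aligned}H(\nu\,|\,\pi_Q)&=H\big(\mathrm{Ber}(a)\,|\,\mathrm{Ber}(1-p^{|Q|})\big)+aH(\nu^+\,|\,\pi_Q^+)\\&\le|Q|\log\tfrac1p+C|Q|\,\mathcal E\big(Q;\sqrt{d\nu/d\pi_Q}\big),\end{aligned}$$
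where we used $p^{|Q|}\le1/2$.

By tensorization of entropy, $H_j$ is at most the sum over blocks $Q$ of the mean of $H(\nu|\pi_Q)$, with $\nu$ the conditional law in $Q$ given the rest of $B_j$. Thus $F_j\le C\ell^d\mathcal E_j$, and
$$\langle F\rangle\le C\ell^d\langle D\rangle. \tag{6}$$

**Step 3: the boundary of the hole dissipates.** Let $3R\le j\le R\ell$. Let $\Gamma_j$ count the pairs of face-adjacent blocks of which exactly one is vacant. For an adjacent pair with union $U$, let $G$ be this event. Then $\pi_U^+(G)\le Cp^{\ell}$, and
$$\pi_U^+(g^2\mathbf 1_G)\le2\operatorname{Var}_{\pi_U^+}(g)+2\pi_U^+(G)\,\pi_U^+(g^2).$$
Apply this to $g_j$ and use (P3). Integrating the variables outside $U$ and summing over pairs gives
$$\mu(\Gamma_j)\le C\mathcal E_j+\epsilon_R. \tag{7}$$
On the event in (5) we have $\Gamma_j\ge1$. Therefore
$$\langle D\rangle\ge c\qquad(t\le\sqrt R). \tag{8}$$

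The grid has at most $CR$ blocks in each direction. Suppose $n_0$ blocks are vacant and $n_1$ are not. Join each vacant block to each nonvacant block by the path that corrects the coordinates in order. Each such path contains a pair counted by $\Gamma_j$, and each adjacent pair lies on at most $CR^{d+1}$ paths. Hence $n_0n_1\le CR^{d+1}\Gamma_j$.

If $B_R$ is vacant, then $n_0\ge c(R/\ell)^d$, and so
$$|\eta\cap B_j|\le(2\ell)^dn_1\le C\ell^{2d}R\,\Gamma_j .$$
Indices $j>R\ell$ contribute only $\epsilon_R$ to $\langle N\rangle$. By (4) and (7),
$$\langle N\rangle\le C\ell^{2d}R\,\langle D\rangle+\epsilon_R. \tag{9}$$

Jensen's inequality gives $F_j+\ell N_j\ge-|B_j|\log(1+\lambda e^{-\ell})$. Combined with (9), this yields
$$-\langle F\rangle\le C\ell^{2d+1}R\,\langle D\rangle+1. \tag{10}$$

**Step 4: contradiction.** By (V), $A_j\le CN_{j+2}$. So (9) bounds the activity term in (2) by $C\ell^{2d+2}R^{-1}\langle D\rangle+\epsilon_R$. For large $R$ we get
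$$\langle F\rangle'\le3I-\tfrac12\langle D\rangle+\epsilon_R .$$
Put $Y(t)=\langle F\rangle(t)+\int_t^T(3I+\epsilon_R)\,ds$. By (4),
$$\langle F\rangle\le Y\le\langle F\rangle+4\ell,\qquad Y'\le-\tfrac12\langle D\rangle .$$
With $b=\ell^{-2d-2}$, inequalities (6), (8) and (10) give, respectively,
$$Y'\le-b\,(Y-4\ell),\qquad Y'\le-b\ \text{ on }[0,\sqrt R],\qquad Y'\le-\frac bR(-Y-1).$$
Since $Y(0)\le CR^d$, the first gives $Y(\sqrt R/2)\le4\ell+1$. The second then gives $Y(\sqrt R)\le-2$. The third then gives
$$-Y(T)-1\ge e^{b(T-\sqrt R)/R}\ge e^{b\sqrt R/2}.$$
For large $R$ this contradicts $|Y(T)|\le CR^d$. ∎

**Proposition 6.** *There is $\theta>0$, depending only on $d,q,\rho,M,\kappa$, such that if $V=\mathbb Z^d$ or all sides of $V$ are at least $C$, then*
$$\mathbb E_\eta e^{\theta\operatorname{dist}(y,\eta_t)}\le Ce^{\theta\operatorname{dist}(y,\eta)-ct}+C\qquad(y\in V,\ \eta\ne\emptyset,\ t\ge0). \tag{11}$$

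**Proof.** Fix a large $R$, and put $r=\rho R$, $T=R^{3/2}$ and $X_t=\operatorname{dist}(y,\eta_t)$.

Suppose $X_0\ge2r$. Choose $o\in V$ within distance $2r$ of a nearest particle, with $|o-y|\le X_0-2r$. Let $\sigma$ be the minimum of $T$ and the first time $B(o,r)$ contains a particle. By Proposition 5, we have $X_\sigma-X_0\le-r$ outside an event $E$ of probability at most $2e^{-\ell}$. By (P2), there is a Poisson variable $\Pi$ of mean $CT$ with
$$X_\sigma-X_0\le-r\mathbf 1_{E^c}+2\rho\Pi\mathbf 1_E .$$
By Cauchy–Schwarz, the right side has mean at most $-r/2$ if $R$ is large. Its absolute value is at most $r+2\rho\Pi$. A Taylor expansion therefore gives $\theta,\gamma>0$ with $\mathbb E e^{\theta X_\sigma+\gamma\sigma}\le e^{\theta X_0}$.

If $X_0<2r$, put $\sigma=T$. In both cases,
$$\mathbb E e^{\theta X_\sigma+\gamma\sigma}\le e^{\theta X_0}+C\mathbf 1\{X_0<2r\}.$$

Iterate this rule to get stopping times $0=\sigma_0<\sigma_1<\cdots$. Each step either lasts time $T$ or decreases $X$ by at least $r$, so the times do not accumulate. Let $\tau\in[t,t+T]$ be the first of them that is at least $t$. The times $\sigma_k$ with $X_{\sigma_k}<2r$ are at least $T$ apart. Summing the last inequality over the steps before $\tau$ therefore gives
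$$\mathbb E e^{\theta X_\tau+\gamma\tau}\le e^{\theta X_0}+Ce^{\gamma t}.$$
By (P2) and the strong Markov property, $\mathbb Ee^{\theta X_{t+T}}\le C\,\mathbb Ee^{\theta X_\tau}$. This proves (11) for times at least $T$. For smaller times use (P2) directly. ∎

## 5. Proofs of Theorems 1 and 2

**Proposition 7.** *Let $V$ be a cube of side $n\ge C$, and put $W(\eta)=|V|^{-1}\sum_{y\in V}e^{\theta\operatorname{dist}(y,\eta)}$. For $\eta\ne\emptyset$ and $t\ge C(\log n)^{2d+2}$,*
$$\|\mathbb P_\eta(\eta_t\in\cdot)-\pi_V^+\|_{\rm TV}\le CW(\eta)e^{-ct}.$$

**Proof.** Put $L=\lceil\log^2n\rceil$ and partition $V$ into blocks with sides in $[L,2L]$. Let $G$ be the set of configurations with no vacant block. Then $\pi(G)\ge1/2$. Let $\tau$ be the time at which the total time spent in $G$ first exceeds $L^{d+1}$.

*The law at time $\tau$.* The trace chain on $G$, obtained by deleting the time spent outside $G$, is reversible for $\pi(\cdot|G)=\bigotimes_Q\pi_Q^+$. Its jump rates dominate the original rates between states of $G$. By (B), (P3) and tensorization, it satisfies a log-Sobolev inequality with constant $CL^d$.

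For a finite reversible chain with log-Sobolev constant $C_{\rm LS}$ and smallest stationary weight $\pi_*$, all transition densities are at most $2$ after time $CC_{\rm LS}(1+\log_+\log(1/\pi_*))$ [DS, §3]. Here this time is at most $CL^d\log n\le L^{d+1}$. Consequently,
$$\mathbb P_\eta(\eta_\tau=\zeta)\le2\pi(\zeta|G)\le4\pi_V^+(\zeta). \tag{12}$$

*The size of $\tau$.* Write $P_t=e^{t\mathcal L}$ for the semigroup. By (11), there are constants $t_0$ and $C_1\ge1$ with $P_{t_0}W\le W/4+C_1$. Let $G_0=\{W\le4C_1\}$, and let $\nu_k$ count the indices $0\le i<k$ with $\eta_{it_0}\in G_0$. Since $W\ge1$, the sequence
$$2^k(4C_1)^{-\nu_k}W(\eta_{kt_0})$$
is a supermartingale. Hence $\mathbb P_\eta(\nu_k\le\delta k)\le W(\eta)e^{-ck}$ for a small constant $\delta>0$.

In a configuration of $G_0$, every block has a particle within distance $C\log n$ of its centre. By (P2) and a union bound, the process then stays in $G$ for the next $t_0$ time units with probability at least $1/2$. A binomial large deviation bound, applied to the successive visits to $G_0$, gives
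$$\mathbb P_\eta(\tau>t/2)\le CW(\eta)e^{-ct}\qquad(t\ge CL^{d+1}). \tag{13}$$

*Relaxation after $\tau$.* By (B) and (P3), the chain on nonempty configurations has spectral gap at least $c$. Let $|\varphi|\le1$ and $\pi_V^+(\varphi)=0$. Then
$$\varphi_*:=\sup_{s\ge t/2}|P_s\varphi|\le\int_{t/2}^\infty|\mathcal LP_s\varphi|\,ds ,$$
so the spectral theorem gives $\|\varphi_*\|_{L^2(\pi_V^+)}\le Ce^{-ct}$. By the strong Markov property, (12) and (13),
$$|\mathbb E_\eta\varphi(\eta_t)|\le\mathbb P_\eta(\tau>t/2)+4\pi_V^+(\varphi_*)\le CW(\eta)e^{-ct}.\qquad∎$$

**Proof of Theorem 2.** The upper bound follows from Proposition 7 and $W\le e^{\theta n}$. For the lower bound, start with one particle in a corner. By (P1), the ball of radius $n/4$ around the opposite corner is still vacant at time $cn$ with high probability. This event has exponentially small probability under $\pi_V^+$. ∎

**Proof of Theorem 1.** We may assume that $t$ is large. For small constants $\delta,a>0$, put $r=\lceil\delta t\rceil$, $s=c_0r\le t/2$ and $U=B(x,2r)$. Let $E$ be the event that every $y\in U$ is within distance $as$ of $\eta_{t-s}$. By (11), Markov's inequality and a union bound,
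$$\mathbb P_\eta(E^c)\le C|U|e^{-\theta as}\big(1+e^{\theta\operatorname{dist}(x,\eta)+2\theta r-ct/2}\big)\le Ce^{\theta\operatorname{dist}(x,\eta)-c't},$$
provided $\delta$ is small.

On $E$, every $y\in U$ is within distance $2as+1$ of $\eta_{t-s}\cap U$. To see this, first move $y$ inward by at most $as+1$. So on the cube $U$ we have $W(\eta_{t-s}\cap U)\le Ce^{2\theta as}$.

During $[t-s,t]$, use (P1) to compare the process with its restriction to $U$, and apply Proposition 7. Given $E$, the law on $B(x,r)$ at time $t$ is within total variation distance
$$Ce^{-cr}+Ce^{2\theta as-cs}+p^{|U|}$$
of $\pi_{B(x,r)}$. Taking $a$ small completes the proof. ∎

## 6. The Brownian net limit

We now prove Theorem 3. In this section constants do not depend on $q$, and $\lesssim$ means inequality up to a power of $\log(1/q)$. Fix $t>0$ and put
$$T=4t/q^3,\qquad h=q^{-3/2},\qquad \varepsilon=1/20,\qquad R=\lceil q^{-1-\varepsilon}\rceil .$$
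We use Section 3 with $\rho=1$, $o=0$ and no tilt, and we index moves by sites. We replace the initial law by $(1-q)\delta_{\eta_0}+q\pi$. This makes all marginals positive and changes probabilities by at most $q$.

### 6.1. The limit

Let $\Lambda\subset\mathbb R$ be a union of $n$ disjoint nondegenerate compact intervals. Let its endpoints perform independent standard Brownian motions with outward drift $1$, annihilating in pairs when they meet. They bound a set $\widehat\Lambda_t$. Put
$$\Psi(\Lambda)=\mathbb P(K\cap\widehat\Lambda_t=\emptyset).$$

The complement of $K$ has countably many components, and the endpoints of $\widehat\Lambda_t$ have atomless laws. So almost surely $K$ meets $\widehat\Lambda_t$ only if it meets its interior. The event defining $\Psi$ is therefore almost surely stable under small perturbations of $K$ and of the endpoints. In particular, $\Psi$ is continuous in the endpoints of $\Lambda$. Moreover,
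$$\mathbb P(\xi_t^K\cap\Lambda=\emptyset)=\Psi(\Lambda). \tag{14}$$

Indeed, in the arrow configurations of [SS], consider the sites from which an arrow path leads into a given finite union of intervals. Backward in time, they form a union of intervals whose endpoints are independent simple random walks, annihilating when they meet. Their outward drift equals the branching probability. Passing to the limit with [SS, Proposition 8.4], which gives convergence of the paths started from convergent initial sets, yields (14).

### 6.2. A dissipation bound

Let $x$ and $x+k$ lie in $B_{j-1}$, with $k\ge1$. Let $G\subset\{x\in\eta\}$ depend only on the sites of $B_j\setminus(x,x+k]$. We claim that
$$\mu\big(G,\ \eta\cap(x,x+k]=\{x+k\}\big)\le2\lambda\mu(G)+\frac{Ck}q\sum_{y=x+1}^{x+k}\Delta_y^j. \tag{15}$$

Given $\zeta$ in the event on the left, move the particle from $x+k$ to $x+1$ by alternating births and deaths, and then delete it. This takes $2k-1$ flips and ends at $\zeta'\in G$ with $\pi(\zeta)=\lambda\pi(\zeta')$. Each flip has conductance $\pi k_y\ge cq\pi(\zeta)$. Each flip also determines $\zeta$, as does $\zeta'$. Now use
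$$g_j(\zeta)^2\le2g_j(\zeta')^2+4k\sum_{\text{flips}}(\nabla g_j)^2,$$
multiply by $\pi(\zeta)$, and sum over $\zeta$. This proves (15).

**Lemma 8.** *Write $N=N_{3R}$ and $D=D_{3R}$. There is $t_0\le h$ such that*
$$\sup_{t_0\le r\le T+h}N(r)+\int_{t_0}^{T+h}D(r)\,dr=o(1/q). \tag{16}$$

**Proof.** The mean birth rate at any site is at most $Cq$. Since $w\le2w'+2(\sqrt w-\sqrt{w'})^2$, the mean death rate at $y\in B_j$ is at most $Cq+2\Delta_y^j$. Hence $\langle A\rangle\le CqR+C\langle D\rangle$, and Lemma 4 gives
$$\langle H\rangle'\le-\tfrac12\langle D\rangle+C\ell^2q/R. \tag{17}$$
Initially $\langle H\rangle\lesssim R$. So there is $t_0\le h$ with $\langle D\rangle(t_0)\lesssim Rq^{3/2}$.

Put $k_0=\lceil q^{-2\varepsilon}\rceil$. At most $Cj/k_0$ particles of $B_j$ have no other particle of $B_j$ within distance $k_0$ to their right. We count the remaining particles with (15), taking $G=\{x\in\eta\}$. This gives
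$$N_j\le C\big(j/k_0+qk_0j+k_0^3q^{-1}D_{j+1}\big).$$
Thus $\langle N\rangle(t_0)\lesssim Rq^{2\varepsilon}\lesssim q^{-1+\varepsilon}$. Since $H_j\le N_j\log(1/q)+Cqj$, the same bound holds for $\langle H\rangle(t_0)$.

Integrating (17) over $[t_0,T+h]$ now gives
$$\sup\langle H\rangle+\int\langle D\rangle\lesssim q^{-1+\varepsilon}.$$
Both $H_j$ and $D_j$ are nondecreasing in $j$. The entropy inequality gives $N\le H_{3R}+CqR$. This proves (16). ∎

### 6.3. Short times

**Lemma 9.** *Fix $n$ and $\delta>0$. Let $\Lambda\subset\mathbb Z$ be a union of at most $n$ intervals, and let $\Lambda'$ be its $\delta/q$-neighbourhood. Uniformly in $\eta$, $\Lambda$ and $r\le2h$:*

* *if $\eta\cap\Lambda'=\emptyset$, then $\mathbb P_\eta(\eta_r\cap\Lambda=\emptyset)=1-o(1)$;*
* *if $\eta\cap\Lambda\ne\emptyset$, then $\mathbb P_\eta(\eta_r\cap\Lambda'\ne\emptyset)=1-o(1)$.*

**Proof.** A vacant interval can be invaded only at its ends, at rate at most $Cq$. Since $qh=o(1/q)$, the first claim follows.

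For the second claim, follow a tag. From any configuration, with probability at least $c$ the occupied neighbours of the tagged particle die before anything else happens at these three sites. The tag then cannot move until a neighbour is born, which happens at rate at most $Cq$. So each holding time exceeds $1/q$ with conditional probability at least $c$. The mean number of jumps by time $2h$ is therefore at most $C(1+qh)=o(1/q)$. ∎

### 6.4. An approximate equation for vacant intervals

Call $\Lambda\subset B_R$ *regular* if it is a union of at most $n$ integer intervals whose lengths and gaps are all at least $3$. Put $U(\Lambda)=\mu(\eta\cap\Lambda=\emptyset)$. For an event $G$ not depending on site $y$, define the net birth current
$$J_y(G)=\mu\big(c_y\,(q-\eta(y))\,\mathbf 1_G\big).$$

For a right endpoint $b$ of $\Lambda$, set
$$\begin{aligned}\alpha_b&=\mu(\eta\cap\Lambda=\{b\})=U(\Lambda\setminus\{b\})-U(\Lambda),\\ \alpha_b^+&=\mu(\eta\cap\Lambda=\emptyset,\ b+1\in\eta)=U(\Lambda)-U(\Lambda\cup\{b+1\}),\\ \sigma_b&=\mu(\eta\cap\Lambda=\{b\},\ b+1\in\eta).\end{aligned}$$
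Left endpoints are treated by reflection throughout. Only flips at endpoints can change the event $\{\eta\cap\Lambda=\emptyset\}$. Hence
$$U'=-\sum_b\mathcal J_b,\qquad \mathcal J_b=q\alpha_b^+-p\sigma_b. \tag{18}$$

Next we differentiate $\sigma_b$. Flips at $b$ contribute $\mathcal J_b$. At $b+1$ the resampling rate is $1+(\beta-1)\eta(b+2)$. Its constant part contributes $q(\alpha_b-\sigma_b)-p\sigma_b=q\alpha_b-\sigma_b$. Thus
$$\sigma_b'=\mathcal J_b+q\alpha_b-\sigma_b+e_b, \tag{19}$$
where
$$\begin{aligned}e_b={}&(1-\beta^{-1})\,J_{b+1}\big(\eta\cap\Lambda=\{b\},\ b+2\in\eta\big)\\&-\sum_{y\in\Lambda\setminus\{b\}}J_y\big(\eta\cap(\Lambda\setminus\{y\})=\{b\},\ b+1\in\eta\big).\end{aligned}$$
In the sum, only $y=b-1$ and the other endpoints can contribute.

Substituting $\sigma_b$ from (19) into (18) gives the exact identity
$$U'=\mathcal GU+\frac p{1+p}\sum_b(e_b-\sigma_b'),\qquad \mathcal GU=\frac q{1+p}\sum_b(p\alpha_b-\alpha_b^+). \tag{20}$$
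Here $\mathcal G$ is the generator under which each endpoint steps outward at rate $q/(1+p)$ and inward at rate $pq/(1+p)$. Under the scaling of Theorem 3, these walks converge to standard Brownian motions with outward drift $1$.

We bound the error $e_b$ by the dissipation. Write $\Delta_y=\Delta_y^{3R}$. The inequality $|w'-w|\le(\sqrt{w'}-\sqrt w)^2+2\sqrt w\,|\sqrt{w'}-\sqrt w|$ and Cauchy–Schwarz give
$$|J_y(G)|\le\Delta_y+C\sqrt{q\,\Delta_y\,\mu(G,\ y\notin\eta)}. \tag{21}$$
For every current in $e_b$, the event $G\cap\{y\notin\eta\}$ requires a second particle at $b+1$ or $b+2$. So (15), with $k=1$ or $2$, gives
$$\sigma_b+\mu(G,\ y\notin\eta)\le Cq\alpha_b+Cq^{-1}(\Delta_{b+1}+\Delta_{b+2}). \tag{22}$$

### 6.5. Proof of Theorem 3

Take $\Lambda\subset\mathbb R$ as in §6.1 and a small $\delta>0$. Constants may now depend on $\Lambda$ and $\delta$.

**A random dual set.** Multiply the endpoints of $\Lambda$ by $2/q$ and round them. Add to each an independent uniform integer in $[-\delta/q,\delta/q]$. Then add one further such integer to all of them, the *common shift*.

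From these points run $2n$ independent walks with the rates of $\mathcal G$. Whenever an interval or a gap shrinks to length $2$, delete that interval or fill that gap, and discard its two walkers. This defines regular sets $\Lambda_s$. We stop if a walker reaches the boundary of $B_R$, which happens before time $T$ with probability $o(1)$. In the estimates below, $\mathbf E$ denotes expectation over the walkers on the event that we have not stopped.

**Averaged errors.** Let discarded walkers continue to move freely. Given the common shift, the $2n$ walkers are then independent, and their point probabilities are at most $Cq$ at all times. Hence $\mathbf E\Delta_y\le CqD$ for any site $y$ within distance $2$ of a given walker.

If $[a,b]$ is a component of $\Lambda_s$, then $\alpha_b$ is at most the probability that $b$ is the first particle in $[a,\infty)$. For fixed $a$, these probabilities sum over $b$ to at most $1$. Summing over the possible labels of the two walkers gives $\mathbf E\alpha_b\le Cq$.

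By (21), (22) and Cauchy–Schwarz, for the measure $\mu_r$ and uniformly in $s$,
$$\mathbf E\sum_b\sigma_b\le C\big(q^2+D(r)\big),\qquad \mathbf E\sum_b|e_b|\le C\big(qD(r)+q^2\sqrt{D(r)}\big). \tag{23}$$
Integrate over $r\in[t_0,T+h]$ and use (16). The first bound integrates to $O(1/q)$. The second integrates to at most
$$q\cdot o(1/q)+Cq^2\sqrt{q^{-3}\,o(1/q)}=o(1).$$

**Approximate duality.** Put $\bar U_r=h^{-1}\int_r^{r+h}U_v\,dv$. Averaging (20) in time replaces $\sigma_b'$ by $h^{-1}(\sigma_b(r+h)-\sigma_b(r))$. By (23), the total contribution of this term is $O(1/(qh))=o(1)$.

Each deletion or filling changes $\bar U$ by at most the time-averaged occupation probabilities of two sites. There are at most $n$ such events, and their times are independent of the common shift. Averaging over that shift bounds their total contribution by $Cq\sup N=o(1)$.

Dynkin's formula for $\bar U_{T-s}(\Lambda_s)$ therefore gives
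$$\mathbf E\,\bar U_T(\Lambda_0)=\mathbf E\,\bar U_{t_0}(\Lambda_{T-t_0})+o(1). \tag{24}$$

**Passage to the limit.** By Lemma 9, Donsker's theorem and the stability noted in §6.1, the right side of (24) converges to $\mathbf E\Psi(\Lambda^*)$. Here $\Lambda^*$ is obtained from $\Lambda$ by moving each endpoint by a random amount of size at most $\delta$.

Apply this with the intervals of $\Lambda$ enlarged by $2\delta$ at each end, and then shrunk by $2\delta$ at each end. By Lemma 9, applied from time $T$, the two resulting left sides of (24) bound $\mathbb P(\frac q2\eta_T\cap\Lambda=\emptyset)$ from below and above, up to $o(1)$. Letting $\delta\to0$ gives
$$\mathbb P\big(\tfrac q2\eta_T\cap\Lambda=\emptyset\big)\longrightarrow\Psi(\Lambda).$$
These avoidance probabilities determine the law of a random closed set. Compactness of $\mathcal F$, continuity of $\Psi$ and (14) now give $\frac q2\eta_T\Rightarrow\xi_t^K$.

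This holds for each $t$ and along every convergent sequence of initial states. Since $\mathcal F$ is compact and the limit is Feller, the rescaled semigroups converge uniformly in the initial state on each continuous test function. By [EK, Theorem 4.2.11], such convergence to a Feller semigroup implies weak convergence in $D([0,\infty),\mathcal F)$. ∎
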